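\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Syz}{Syz}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Syzygy Theorems via Comparison of Euler Characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We strengthen the Evans--Griffith Syzygy Theorem enough to prove the Buchsbaum--Eisenbud--Horrocks conjecture on Betti numbers in codimension five, its first open case. The result holds over every local ring containing a field and over every complete intersection, in particular over all regular local rings of mixed characteristic. We also prove the conjecture for almost complete intersection ideals of any grade $c$ in any local ring. For these ideals we raise the lower bound on the rank of the $k^{th}$ syzygy to the optimal value $\binom{c-1}{k-1}$ when $k\leq c/2+1$.
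\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m)$ be a Noetherian local ring and let $M\neq 0$ be a finitely generated $R$-module. Our aim is to understand how the codimension of $M$, that is, the height of its annihilator, forces the syzygies of $M$ to be large.

Let $(F,d)$ be the minimal free resolution of $M$. We write $\beta_i=\beta_i(M)$ for the rank of $F_i$ and $\Syz_k(M)$ for the image of $d_k$. If a non-zerodivisor kills $M$, then $\Syz_k(M)$ has rank
$$r_k=r_k(M)=\beta_{k-1}-\beta_{k-2}+\cdots\pm\beta_0,$$
so that $\beta_k=r_k+r_{k+1}$. The basic lower bound on ranks of syzygies is the following.

\begin{thm}[Syzygy Theorem]
Over a local ring, a non-free $k^{th}$ syzygy of finite projective dimension has rank at least $k$.
\end{thm}

Evans and Griffith \cite{EG} proved this for domains containing a field. Griffith and Seceleanu \cite{GS} treated unramified Cohen--Macaulay rings of mixed characteristic $p$, where they obtained it for the $j^{th}$ syzygies of $M$, $j\geq k$, whenever $p\Ext^{k+1}_R(M,\cdot)\equiv 0$. They also recorded the stronger bound $2j-1$, away from the end of the resolution, when $pM=0$. The Syzygy Theorem is now known for all local rings, as a consequence of Andr\'e's construction of big Cohen--Macaulay algebras \cite{An}. Examples of Bruns \cite{Br} show that it is sharp, but these examples have codimension two. In higher codimension much more is expected \cite{BE}, \cite[Problem 24]{Ha}.

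\begin{conj}[Buchsbaum--Eisenbud, Horrocks]\label{BEH}
If $M$ has finite projective dimension and codimension $c\geq 1$, then
\begin{enumerate}
\item $\beta_i(M)\geq\binom{c}{i}$ for all $i$;
\item more strongly, $r_k(M)\geq\binom{c-1}{k-1}$ for all $k\geq 1$.
\end{enumerate}
\end{conj}

The conjecture is classical for $c\leq 4$. It is also known for several special classes of modules, surveyed in \cite{BG}. Walker \cite{W} and VandeBogert and Walker \cite{VW} proved its consequence $\sum\beta_i\geq 2^c$ for large classes of rings. Part (1) has remained open for $c=5$, even over polynomial rings; Boocher, Huang and Wolf \cite{BHW} recently settled that case for graded Gorenstein algebras with pure resolution. For almost complete intersections, Dugger \cite{Du} proved the bound on the sum of the Betti numbers and several partial binomial bounds. His question whether an ideal of height five can have Betti numbers $1,6,9,10,12,6$ is recorded as open in \cite{BG}.

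We prove the following statements.
\begin{itemize}
\item Suppose $R$ contains a field or is a complete intersection, and $M$ has finite projective dimension and codimension five. Then $r_3\geq 4$, and Conjecture \ref{BEH}(1) holds for $M$ (Theorem \ref{main}).
\item Suppose $R$ is arbitrary and $I$ is an ideal of grade $c$ generated by $c+1$ elements. Then $\beta_i(R/I)\geq\binom ci$ for all $i$, and $r_k(R/I)\geq\binom{c-1}{k-1}$ for $k\leq c/2+1$. The rank bound holds in a smaller range for ideals with more generators (Theorems \ref{aci} and \ref{ranks}).
\end{itemize}
All the binomial bounds are attained by Koszul complexes.

In section two we reduce the case of codimension five to two assertions about third syzygies. Section three establishes two identities among Euler characteristics of exterior powers on the punctured spectrum, and section four deduces the two assertions from them. The fifth section, which is independent of the preceding ones, concerns ideals with few generators. In the sixth we return to the hypothesis of \cite{GS} and show that over a regular ring it yields Conjecture \ref{BEH}(2) in codimension at most six. The final section describes what remains open.

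\section{Reductions}

\subsection{Reduction to modules of finite length}\label{finlength}

Let $M$ have finite projective dimension and codimension $c\geq 1$. Localize at a prime of height $c$ in the support of $M$, and complete. This does not increase any $\beta_i$ or $r_k$. It also preserves the properties of containing a field and of being a complete intersection. The module now has finite length. By the New Intersection Theorem \cite{Ro} and the Auslander--Buchsbaum formula, the ring is Cohen--Macaulay of dimension $c$ and $F$ has length $c$. The dual of $F$ is then the minimal resolution of $M^\vee=\Ext^c_R(M,R)$, whence
$$M^{\vee\vee}\simeq M,\qquad \beta_i(M^\vee)=\beta_{c-i}(M),\qquad r_k(M^\vee)=r_{c+1-k}(M).$$

\subsection{Reduction to third syzygies}

\begin{prop}\label{reduction}
Let $R$ be Cohen--Macaulay of dimension five. Suppose that every nonzero module of finite length and finite projective dimension satisfies $r_3\geq 4$ and $(r_2,r_3)\neq(5,4)$. Then Conjecture \ref{BEH}(1) holds for all such modules.
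\end{prop}

\begin{proof}
The maximal minors of $d_1$ generate an ideal of height five. Macaulay's bound on the height of this ideal gives $r_2=\beta_1-\beta_0\geq 4$, so $\beta_1\geq 5$. If $r_2=4$, then the Buchsbaum--Rim complex of $d_1$ is the minimal resolution \cite[A2.6]{Ei}, and $\beta_2=\binom{\beta_0+4}{3}\geq 10$. If $r_2\geq 5$, the hypothesis gives $\beta_2=r_2+r_3\geq 10$. The bounds on $\beta_3,\beta_4,\beta_5$ follow by passing to $M^\vee$.
\end{proof}

\section{Euler characteristics on the punctured spectrum}

In this section and the next, $R$ is a complete Cohen--Macaulay local ring of dimension five, with canonical module $\omega$ and punctured spectrum $U$. We use coefficients in the maximal Cohen--Macaulay module $N=R\oplus\omega$, because $\RHom_R(N,\omega)\simeq N$. We write $\ell$ for length and $\chi$ for the alternating sum of the lengths of cohomology. For a complex $P$ of free modules we set $h^i(P)=\ell\,H^i(P\otimes N)$.

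\subsection{Models of vector bundles}

\begin{defn}
A \emph{model} of a vector bundle $V$ on $U$ is a complex $P=(P^0\ra\cdots\ra P^s)$ of finite free $R$-modules whose restriction to $U$ is a right resolution of $V$.
\end{defn}

Since $N$ has depth five, a model satisfies $H^i(P\otimes N)=H^i(U,V\otimes N)$ for $i\leq 3$. We may therefore write $h^i(V)=h^i(P)$ for $i=1,2,3$, and we set
$$\epsilon(V)=-h^1(V)+h^2(V)-h^3(V),\qquad \kappa(P)=\sum_{i\geq 4}(-1)^ih^i(P).$$
The determinant of $V$ is the restriction of $\det P=\bigotimes(\det P^i)^{(-1)^i}$, so it is trivial.

To avoid restrictions on the characteristic we use the derived powers of Dold and Puppe \cite{DP}. A cochain complex $P$ in non-negative degrees corresponds to a cosimplicial module. Applying $\Lambda^j$ or $S^j$ in each degree and normalizing gives complexes $\Lambda^jP$ and $S^jP$. For chain complexes one uses simplicial modules instead. We identify a (co)simplicial module with its normalization; by the Eilenberg--Zilber theorem this respects tensor products up to natural homotopy equivalence. We use the following standard properties.
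\begin{itemize}
\item Derived powers commute with base change and preserve homotopy equivalences.
\item If $P$ is finite free in degrees $[0,s]$, its $j^{th}$ powers are finite free in degrees $[0,js]$.
\item A filtration of $P$ with locally free quotients $P_\alpha$ induces a filtration of $\Lambda^jP$ with quotients $\bigotimes_\alpha\Lambda^{j_\alpha}P_\alpha$, where $\sum j_\alpha=j$.
\item The alternating sum of the terms of $\Lambda^jP$ is obtained from that of $P$ by the operation $\lambda^j$.
\end{itemize}
In particular, if $P$ is a model of $V$, then $\Lambda^jP$ and $S^jP$ are models of $\Lambda^jV$ and $S^jV$.

Let $P$ and $P'$ be models of $V$ and $V^*$. The map $(P'^0)^*\ra V\ra P^0$ on $U$ extends uniquely to $R$. It gives a complex
$$C(P,P'):\qquad\cdots\ra(P'^1)^*\ra(P'^0)^*\ra P^0\ra P^1\ra\cdots,$$
with $P^0$ in degree zero, which is exact on $U$.

\begin{lem}\label{splice}
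With this notation, $h^i(V)=h^{4-i}(V^*)$ for $i=1,2,3$. Hence $\epsilon(V)=\epsilon(V^*)$. Moreover
$$\chi(C(P,P')\otimes N)=\epsilon(V)+\kappa(P)+\kappa(P').$$
\end{lem}

\begin{proof}
Put $C=C(P,P')$ and $C'=C(P',P)$. We have $\RHom(C\otimes N,\omega)\simeq C^*\otimes N$, so local duality gives $h^i(C)=h^{5-i}(C^*)$. As $C^*\simeq C'[-1]$, this reads $h^i(C)=h^{4-i}(C')$. Therefore $h^i(C)$ equals $h^i(P)$ for $i\geq 1$ and equals $h^{4-i}(P')$ for $i\leq 3$. Both assertions follow.
\end{proof}

\subsection{A splitting principle}

We compute such Euler characteristics by a version of Roberts' splitting principle for complexes \cite{Ro}. Let $P$ be a bounded complex of finite free modules whose cohomology is locally free on $U$, and let $\p\neq\m$ be a prime. Over the fraction field of $R/\p$, choose in each term of $P$ a complete flag that passes through the boundaries and the cycles. Do this compatibly with the isomorphisms between each term modulo its cycles and the boundaries in the next term.

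Let $X$ be the closure of the resulting point in the product of the flag schemes over $R/\p$, and let $X^\circ$ be the preimage of $U$. Then $X$ is integral, projective and birational over $\Spec R/\p$, and its closed fiber has dimension at most four. The flags extend to flags of subbundles on $X$. On $X^\circ$ the cycles and boundaries are subbundles, and a subbundle is determined by its generic fiber. Hence the pullback $P_X$ has a filtration by subcomplexes in which each quotient $P_\alpha$ is either a single line bundle, or a two-term complex of line bundles $L_\alpha\ra L'_\alpha$ whose map is an isomorphism on $X^\circ$.

Let $A$ be the free abelian group with one generator for each line bundle in this list, and let $\LL^a$ be the tensor product of line bundles corresponding to $a\in A$. Let $\sigma:A\ra A$ replace the source $L_\alpha$ of each two-term quotient by $L'_\alpha$ and fix the other generators. Then $\LL^a$ and $\LL^{\sigma a}$ are identified on $X^\circ$. Their intersection $\mathcal F$ inside the sheaf of rational sections agrees with both on $X^\circ$, so we may define
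$$\varphi(a)=\chi(X,\LL^a/\mathcal F)-\chi(X,\LL^{\sigma a}/\mathcal F).$$
Extend $\varphi$ linearly to the group ring $\Z[A]=\bigoplus\Z e^a$. This is a $\lambda$-ring with $\lambda_t(e^a)=1+e^at$, and it has the involution $(e^a)^*=e^{-a}$.

\begin{defn}
A complex on $X$ is \emph{elementary} if its terms are direct sums of bundles $\LL^a$ with a common value $\sigma a=b$, and the above identifications turn it on $X^\circ$ into $\LL^b\otimes_\Z Z$, where $Z$ is a bounded exact complex of finite free abelian groups. An \emph{admissible} complex $\mathcal C$ is one equipped with a finite filtration with elementary quotients. Its class $[\mathcal C]\in\Z[A]$ is the alternating sum of the $e^a$ that occur.
\end{defn}

A two-term quotient $P_\alpha$ is elementary. So is $\Lambda^jP_\alpha$ for $j\geq 1$, since $\Lambda^j(\Z\xrightarrow{1}\Z)$ is contractible. Elementary complexes are closed under shifts, duals, twists by $\LL^a$, and tensor products, whether ordinary or (co)simplicial.

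\begin{lem}\label{poly}
The function $\varphi$ is a polynomial of degree at most five on $A$, and $\chi(X,\mathcal C)=\varphi([\mathcal C])$ for every admissible complex $\mathcal C$.
\end{lem}

\begin{proof}
Let $\Delta_\alpha$ be the zero scheme of $L_\alpha\ra L'_\alpha$ and put $v_\alpha=L'_\alpha-L_\alpha\in A$. Then
$$\varphi(a)-\varphi(a-v_\alpha)=\chi(\Delta_\alpha,\LL^a|_{\Delta_\alpha}).$$
The scheme $\Delta_\alpha$ is supported on the closed fiber. By Snapper's theorem \cite[Chapter I]{Kl}, the right side is a polynomial in $a$ of degree at most $\dim\Delta_\alpha\leq 4$. Since $A=\sigma A\oplus\bigoplus\Z v_\alpha$ and $\varphi$ vanishes on $\sigma A$, summation proves the first assertion.

For the second we may assume that $\mathcal C$ is elementary. The complex $\mathcal C'=\LL^b\otimes Z$ is exact on all of $X$. Let $\mathcal C''=\mathcal C\cap\mathcal C'$ inside their common complex of rational sections. Then $\chi(\mathcal C)=\chi(\mathcal C/\mathcal C'')-\chi(\mathcal C'/\mathcal C'')$. Computed term by term, this is $\varphi([\mathcal C])$.
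\end{proof}

To return from $X$ to $R$ we use the following observation.

\begin{lem}\label{descent}
Let $C_i$ be finitely many bounded complexes of finite free modules, exact on $U$, and let $n_i\in\Z$. Suppose that for each $\p\neq\m$ there is an $X$ as above with $\sum n_i\chi(X,(C_i)_X)=0$. Then $\sum n_i\chi(C_i\otimes B)=0$ for every finitely generated module $B$.
\end{lem}

\begin{proof}
The function $\theta(B)=\sum n_i\chi(C_i\otimes B)$ is additive. It vanishes on $R/\m$, since the alternating sum of the ranks in each $C_i$ is zero. By the projection formula the hypothesis says that $\sum(-1)^q\theta(H^q(X,\OO_X))=0$. This sum equals $\theta(R/\p)$ plus terms involving modules of smaller dimension. Induction on dimension finishes the proof.
\end{proof}

\subsection{Two identities}

\begin{prop}\label{rankfive}
If $P$ is a model of a bundle $V$ of rank five, then
$$\epsilon(\Lambda^2V)+\kappa(\Lambda^2P)+\kappa(\Lambda^3P)=0.$$
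\end{prop}

\begin{proof}
The complex $\Lambda^2P\otimes(\det P)^{-1}$ is a model of $(\Lambda^3V)^*$. Put $C=C(\Lambda^3P,\Lambda^2P\otimes(\det P)^{-1})$. By Lemmas \ref{splice} and \ref{descent} it suffices to prove that $\chi(X,C_X)=0$ when $X$ splits $P$.

The quotients $P_\alpha$ that are single line bundles come from a flag in a rank five subbundle $\tilde V\subseteq P^0_X$ extending $V$. Call them $L_1,\dots,L_5$. All other quotients have two terms, so $\Lambda^jP_X/\Lambda^j\tilde V$ is admissible. Write $\det P_X=\LL^\delta$; then $\sigma\delta=L_1+\cdots+L_5$. The middle differential of $C_X$ factors through a map
$$\Lambda^2\tilde V^*\otimes\LL^\delta\ra\Lambda^3\tilde V,$$
because it does so on $X^\circ$, where this map is the canonical isomorphism. The map respects the filtrations induced by the flag. The quotients are the elementary complexes $L_a^{-1}L_b^{-1}\LL^\delta\ra L_cL_dL_e$, with $\{a,b,c,d,e\}=\{1,\dots,5\}$. The rest of $C_X$ consists of the quotient complex $\Lambda^3P_X/\Lambda^3\tilde V$ and the subcomplex $(\Lambda^2P_X/\Lambda^2\tilde V)^*\otimes\LL^\delta[1]$. Thus $C_X$ is admissible, with class
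$$\Phi=\lambda^3p-e^\delta(\lambda^2p)^*,$$
where $p=\sum n_ae^a$ is the alternating sum of the line bundles in $P_X$.

Let $\ch:\Z[A]\ra\prod_wS^w(A_\Q)$ send $e^a$ to $\exp(a)$, and put $p_w=\sum n_aa^w$. Here $p_0=5$ and $p_1=\delta$. By Newton's formulas, the component of $\ch\Phi$ in degree $w$ is a universal polynomial in $p_1,\dots,p_w$. If $p$ is replaced by $e^{x_1}+\cdots+e^{x_5}$ for independent variables $x_i$, then $\Phi$ becomes zero while $p_1,\dots,p_5$ become algebraically independent. So the universal polynomial is zero for $w\leq 5$. Since $\varphi$ has degree at most five, $\varphi(\Phi)=0$, and Lemma \ref{poly} applies.
\end{proof}

We fix the following notation until the end of section four. Let $M\neq 0$ be a module of finite length with a finite free resolution $F$ of length five, not necessarily minimal. Let $r_k$ be the rank of $d_k$, and let $Q$ and $E$ be the images of $d_2$ and $d_3$ on $U$. Then
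$$G=(F_2\ra F_1\ra F_0)\qquad\text{and}\qquad G^\vee=(F_3^*\ra F_4^*\ra F_5^*)$$
are models of $E$ and $E^*$. Put $\nu=\ell(M\otimes N)>0$. By the acyclicity lemma $F\otimes N$ resolves $M\otimes N$, so $\epsilon(E)=\epsilon(E^*)=\nu$.

\begin{prop}\label{square}
One has
$$\epsilon(\Lambda^2E)+\kappa(\Lambda^2G)+\kappa(\Lambda^2G^\vee)=r_3\nu+\chi(\Lambda^2F\otimes N).$$
\end{prop}

\begin{proof}
Put $C=C(\Lambda^2G,\Lambda^2G^\vee)$ and $G'=(G^\vee)^*$, and let $X$ split $F$. All the quotients of $F_X$ have two terms. Those in degrees $3,2$ are cut into single line bundles in $G_X$ and $G^\vee_X$, and the others remain intact. As in the previous proof, $C_X$ is admissible: its middle differential is $\Lambda^2d_3$, and the corresponding quotients are $L_\alpha L_\beta\ra L'_\alpha L'_\beta$. The complexes $(G'\otimes F)_X$ and $\Lambda^2F_X$ are admissible as well.

Let $f,g,g'\in\Z[A]$ be the alternating sums of the line bundles in $F_X,G_X,G'_X$. Then $g=g'+f$, so
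$$[C_X]=\lambda^2g-\lambda^2g'=g'f+\lambda^2f.$$
Lemmas \ref{poly} and \ref{descent} give $\chi(C\otimes N)=\chi(G'\otimes F\otimes N)+\chi(\Lambda^2F\otimes N)$. The first term on the right is $r_3\nu$, and Lemma \ref{splice} evaluates the left side.
\end{proof}

\section{Syzygy Theorems via exterior powers}

\subsection{The second exterior power}

The use of the second Adams operation to bound resolutions is due to Walker \cite{W}. Here we combine it with Proposition \ref{square} to bound a single rank.

\begin{thm}\label{rankfour}
If $R$ contains a field or is a complete intersection, then $r_3\geq 4$.
\end{thm}

\begin{proof}
Let $\ch_w(F)$ be the local Chern characters of $F$, let $\tau_w(N)$ be the components of the Riemann--Roch class of $N$, and put $\chi_w=\ch_w(F)(\tau_w(N))$. We use the following known facts.
\begin{enumerate}
\item $\chi(F\otimes N)=\sum_w\chi_w$, by the local Riemann--Roch formula \cite[\S18.3]{Fu}.
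\item The Adams operation $\psi^2[F]=[F\otimes F]-2[\Lambda^2F]$ of \cite{GiS} multiplies $\ch_w$ by $2^w$ \cite{KR}.
\item $\tau_w(\omega)=(-1)^{5-w}\tau_w(R)$ \cite[\S18.3]{Fu}. Hence $\chi_w=0$ for even $w$.
\item $\ch_1(F)=0$, since $F$ is exact outside a closed set of grade at least two \cite{Ro1}.
\item The Dutta multiplicity $\ch_5(F)([\Spec R])$, which equals $\chi_5/2$, is positive if $R$ contains a field \cite{Ro}, \cite{KR}. If $R$ is a complete intersection it equals $\ell(M)$, because then $\tau(R)=[\Spec R]$ \cite[\S18.3]{Fu}.
\end{enumerate}
Thus $\nu=\chi_3+\chi_5$ with $\chi_5\geq 0$. Also $\chi(F\otimes F\otimes N)=\chi(F\otimes M\otimes N)=0$. Therefore
$$\chi(\Lambda^2F\otimes N)=-4\chi_3-16\chi_5\leq-4\nu.$$
The complexes $\Lambda^2G$ and $\Lambda^2G^\vee$ lie in degrees $[0,4]$, so $\kappa$ is non-negative on both. Proposition \ref{square} now gives $\epsilon(\Lambda^2E)\leq(r_3-4)\nu$. If $r_3\leq 3$, the right side is negative. But then $\Lambda^2E$ is $0$, $\OO_U$ or $E^*$, so the left side is $0$ or $\nu$, a contradiction.
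\end{proof}

\subsection{The third exterior power}

The results of this subsection need no further hypothesis on $R$. The complex $\mathcal B_j$ in the next proof is an analogue for modules of the approximation complexes of Herzog, Simis and Vasconcelos \cite{HSV}.

\begin{lem}\label{growth}
If $r_2=5$, there is an integer $t\geq 0$ such that
$$h^3(\Lambda^2E)-\kappa(\Lambda^2G)=5\nu+t\qquad\text{and}\qquad\kappa(\Lambda^3G)\geq 15\nu+5t.$$
\end{lem}

\begin{proof}
We work with cosimplicial modules. Let $P=(F_1\ra F_0)$, which is a model of the rank five bundle $Q$. Regard
$$\Gamma_i=H^0(\Lambda^iP\otimes N)=\Gamma(U,\Lambda^iQ\otimes N)$$
as a constant cosimplicial submodule of $\Lambda^iP\otimes N$, and let $D_i$ be the quotient. Then $D_0=0$, and $D_i$ has cohomology of finite length, concentrated in degrees $[1,i]$.

We have $\kappa(\Lambda^2P)=\kappa(\Lambda^3P)=0$ for degree reasons, so Proposition \ref{rankfive} gives $\epsilon(\Lambda^2Q)=0$. Since $\Lambda^3Q\simeq(\Lambda^2Q)^*$, Lemma \ref{splice} gives $\epsilon(\Lambda^3Q)=0$ and $h^1(\Lambda^3Q)=h^3(\Lambda^2Q)=0$. Consequently
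\begin{equation}\label{Dfacts}
\chi(D_1)=-\nu,\qquad\chi(D_2)=\chi(D_3)=0,\qquad H^1(D_3)=0.
\end{equation}

\smallskip
\emph{Step 1: three Koszul complexes.} For $j=2,3$ consider the double complexes $\mathcal A_j\ra\mathcal B_j\subseteq\mathcal K_j$ whose $p^{th}$ columns, for $0\leq p\leq j$, are
$$\Lambda^{j-p}F_2\otimes N\otimes S^pP\ \longrightarrow\ \Gamma_{j-p}\otimes S^pP\ \subseteq\ \Lambda^{j-p}P\otimes N\otimes S^pP.$$
They are obtained from the Koszul complexes of the three maps $F_2\ra P$, $Q\ra P$ and $P=P$ on $U$ by tensoring with $N$ and taking sections. We use the same letters for the total complexes.

For a surjection $B\ra B''$ of finite free modules with kernel $B'$, the sequence
$$0\ra\Lambda^jB'\ra\Lambda^jB\ra\Lambda^{j-1}B\otimes B''\ra\cdots\ra S^jB''\ra 0$$
is split exact. Applied to the identity of $P$, this shows that $\mathcal K_j$ is exact. Next factor $F_2\ra P$ through its mapping cocylinder $B$. Then $F_2\ra B$ is a homotopy equivalence, and $B\ra P$ is surjective with kernel isomorphic to $G$. Applying the sequence to $B\ra P$ shows that $\mathcal A_j$ is quasi-isomorphic to $\Lambda^jG\otimes N$.

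\smallskip
\emph{Step 2: comparison of $\mathcal A_j$ and $\mathcal B_j$.} The map $\Lambda^iF_2\otimes N\ra\Gamma_i$ is bijective for $i=0$. It is surjective for $i=1$, since $F\otimes N$ is acyclic. Consider the cone of $\mathcal A_j\ra\mathcal B_j$, recalling that $S^pP$ lies in degrees $[0,p]$. Its column $j$ is exact. Its column $j-1$ has cohomology in total degrees at most $2j-3$. Each column $p\leq j-2$ lies in total degrees at most $2j-4$. Hence
\begin{equation}\label{compare}
H^q(\Lambda^jG\otimes N)\ra H^q(\mathcal B_j)\ \text{ is onto for }q=2j-2\text{ and bijective for }q>2j-2.
\end{equation}
Put $\mathcal D_j=\mathcal K_j/\mathcal B_j$. Its columns are $D_{j-p}\otimes S^pP$ for $0\leq p<j$, and $H^{q}(\mathcal B_j)\simeq H^{q-1}(\mathcal D_j)$. We write $b_j^q$ for the length of this module.

\smallskip
\emph{Step 3: the case $j=2$.} The cohomology of $\mathcal D_2$ lies in degrees $[1,3]$, and $\chi(\mathcal D_2)=\chi(D_2)-5\chi(D_1)=5\nu$ by (\ref{Dfacts}). Set
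$$T=H^1(\mathcal D_2)=\ker\big(H^1(D_2)\ra H^1(D_1\otimes P)\big),\qquad t=\ell(T).$$
Then $-t+b_2^3-b_2^4=5\nu$. By (\ref{compare}), $b_2^3=h^3(\Lambda^2E)$ and $b_2^4=\kappa(\Lambda^2G)$. This proves the first assertion.

\smallskip
\emph{Step 4: the case $j=3$.} By (\ref{Dfacts}) the cohomology of $\mathcal D_3$ lies in degrees $[2,5]$, and
$$\chi(\mathcal D_3)=\chi(D_3)-5\chi(D_2)+15\chi(D_1)=-15\nu.$$
Together with (\ref{compare}) this gives
$$\kappa(\Lambda^3G)\geq b_3^4-b_3^5+b_3^6=15\nu+\ell\,H^2(\mathcal D_3).$$
The double complex $\mathcal D_3$ has three columns and $H^1(D_3)=0$. Its spectral sequence therefore exhibits
$$T'=\ker\big(H^1(D_2\otimes P)\ra H^1(D_1\otimes S^2P)\big)$$
as a subquotient of $H^2(\mathcal D_3)$. The map defining $T'$ factors through $H^1((D_1\otimes P)\otimes P)$. For any cosimplicial module $D$ with $H^0(D)=0$ there is a natural isomorphism
$$H^1(D\otimes P)\simeq\ker\big(H^1(D)\otimes F_1\ra H^1(D)\otimes F_0\big).$$
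Applying this to the map $D_2\ra D_1\otimes P$, we see that $T'$ contains the kernel of $T\otimes F_1\ra T\otimes F_0$. That kernel has length at least $r_2t=5t$, which proves the second assertion.
\end{proof}

\begin{thm}\label{fivefive}
If $r_2=5$, then $r_3\geq 5$.
\end{thm}

\begin{proof}
Suppose that $r_3\leq 4$. After adding copies of $R\xrightarrow{1}R$ to $F$ in degrees $3,2$, we may assume that $r_3=4$. Then $W=\Lambda^2E$ is self-dual, so $h^1(W)=h^3(W)$ by Lemma \ref{splice}.

Apply Proposition \ref{rankfive} to the model $G\oplus R$ of $E\oplus\OO_U$. We have $\Lambda^j(G\oplus R)=\Lambda^jG\oplus\Lambda^{j-1}G$ and $\kappa(G)=0$. Using Lemma \ref{growth} in the last line, we obtain
\begin{align*}
0&=\epsilon(W)+\epsilon(E)+2\kappa(\Lambda^2G)+\kappa(\Lambda^3G)\\
&=h^2(W)+\nu-2\big(h^3(W)-\kappa(\Lambda^2G)\big)+\kappa(\Lambda^3G)\\
&\geq\nu-2(5\nu+t)+15\nu+5t=6\nu+3t.
\end{align*}
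This is impossible, since $\nu>0$.
\end{proof}

\subsection{Applications to Betti numbers}

\begin{thm}\label{main}
Let $R$ be a Noetherian local ring that contains a field or is a complete intersection, for instance any regular local ring. Let $M$ be a finitely generated module of finite projective dimension and codimension five. Then $\Syz_3(M)$ has rank at least four, and $\beta_i(M)\geq\binom5i$ for all $i$.
\end{thm}

\begin{proof}
By \S\ref{finlength} we may assume that $R$ is complete and Cohen--Macaulay of dimension five and that $M$ has finite length. Theorem \ref{rankfour} gives the first assertion. Together with Theorem \ref{fivefive} it verifies the hypothesis of Proposition \ref{reduction}.
\end{proof}

\section{Syzygy Theorems via Koszul homology}

In this section $(R,\m,\Bbbk)$ is any Noetherian local ring, and $I=(f_1,\dots,f_{c+s})$ is a proper ideal of grade $c\geq 1$, with $s\geq 1$. We do not assume finite projective dimension. Let $F$ be the minimal resolution of $R/I$ and let $K$ be the Koszul complex on the $f_i$. By grade sensitivity, $H_i(K)=0$ for $i>s$ \cite[\S1.6]{BH}.

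\subsection{Betti numbers via truncated Euler characteristics}

Bounding Betti numbers by lengths of $\Tor$ modules is a familiar device; see for example \cite{W}. For almost complete intersections it gives the exact binomial bound once it is applied to alternating sums.

\begin{thm}\label{aci}
If $I$ has grade $c$ and is generated by $c+1$ elements, then $\beta_j(R/I)\geq\binom cj$ for all $j$.
\end{thm}

\begin{proof}
Localize $F$ and $K$ at a minimal prime of $I$, keeping the original numbers $\beta_j$ and $r_j$. Put $\ell_i=\ell\,H_i(K)$. The Euler characteristic of a Koszul complex is non-negative \cite[\S4.7]{BH}, so $\ell_1\leq\ell_0$.

For a chain complex $C$ in non-negative degrees with homology of finite length, put
$$\chi_{\leq j}(C)=\sum_{i\leq j}(-1)^{j-i}\ell\,H_i(C).$$
By the long exact homology sequence, $\chi_{\leq j}$ is subadditive on short exact sequences. For a module $B$ of finite length we have
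$$\chi_{\leq j}(F\otimes B)=r_{j+1}\ell(B)-\ell\big(\operatorname{im}(d_{j+1}\otimes B)\big)\leq r_{j+1}\ell(B).$$
The kernel of $K\ra R/I$ is quasi-isomorphic to $H_1(K)$ placed in degree one. Tensoring with $F$ therefore gives
$$\chi_{\leq j}(F\otimes K)\leq r_{j+1}\ell_0+r_j\ell_1\leq\beta_j\ell_0.$$
On the other hand, $F\otimes K$ is quasi-isomorphic to $R/I\otimes K$, whose differential is zero. So the left side equals $\ell_0\sum_{i\leq j}(-1)^{j-i}\binom{c+1}{i}=\ell_0\binom cj$.
\end{proof}

In particular, Dugger's sequence $1,6,9,10,12,6$ does not occur in grade five over any local ring.

\subsection{Ranks of syzygies via intersecting families}

Lift the identity of $R/I$ to a chain map $\phi:K\ra F$. Let $J$ be the kernel of $\phi\otimes\Bbbk$. It is a graded subspace of the exterior algebra $K\otimes\Bbbk=\Lambda(\Bbbk^{c+s})$.

\begin{lem}\label{nilp}
The product of any $s+1$ elements of $J$ is zero.
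\end{lem}

\begin{proof}
The homotopy fiber of $\phi$ has no homology in degrees $\leq 0$. It is therefore represented by a map $L\ra K$, where $L$ is a free complex in degrees $\geq 1$. Both $K\otimes\Bbbk$ and $F\otimes\Bbbk$ have zero differential, so $J$ is the image of $H(L\otimes\Bbbk)$. Multiplication in $K$ gives a chain map $L^{\otimes(s+1)}\ra K$. Its source is free and lies in degrees $>s$, where $K$ is exact. Hence the map is null-homotopic, and it induces zero on homology after tensoring with $\Bbbk$.
\end{proof}

We need two theorems on families of sets. Let $\mathcal S$ be a family of $j$-element subsets of an $n$-element set, with no $s+1$ pairwise disjoint members. Then
\begin{equation}\label{matching}
|\mathcal S|\leq\binom nj-\binom{n-s}{j},
\end{equation}
provided that $s=1$ and $n\geq 2j$ (Erd\H{o}s--Ko--Rado \cite{EKR}), or that $n\geq(2s+1)j-s$ (Frankl \cite{Fr}). We transfer this bound to the exterior algebra by leading terms, following Scott and Wilmer \cite{SW}.

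\begin{thm}\label{ranks}
Let $I$ have grade $c$ and be generated by $c+s$ elements, and let $k\geq 2$. Suppose that $s=1$ and $2k-2\leq c$, or that $(2s+1)(k-2)+2\leq c$. Then $\Syz_k(R/I)$ has rank at least $\binom{c-1}{k-1}$.
\end{thm}

\begin{proof}
Put $j=k-1$ and $n=c+s-1$. The hypotheses then become exactly those of (\ref{matching}).

Let $\mathfrak q$ be a minimal prime of $R$. Choose a valuation ring $O$ of the fraction field of $R/\mathfrak q$ that dominates $R/\mathfrak q$, and let $\Bbbk'$ be its residue field. Since $I\not\subseteq\mathfrak q$, the matrix $d_k$ has rank $r_k$ over $O$. Write $f_i=yu_i$ in $O$, where $y\neq 0$ generates $IO$. Over $O$ the differential of $K$ is $y\iota_u$, where $\iota_u$ is contraction with $u=(u_i)$. Thus $d_k\phi_k=y\,\phi_j\iota_u$. It follows that $r_k$ is at least the rank of $\phi_j\iota_u$, and hence at least the rank of its reduction to $\Bbbk'$.

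The reduction $\bar u$ is a nonzero linear form. Its kernel $V$ has dimension $n$, and the image of $\iota_{\bar u}$ in degree $j$ is $\Lambda^jV$. Therefore
$$r_k\geq\binom nj-\dim J',\qquad\text{where }J'=(J\otimes\Bbbk')\cap\Lambda^jV.$$
Choose a basis $e_1,\dots,e_n$ of $V$ and order the monomials $e_S$ by the weight $\sum_{i\in S}2^i$. Let $\mathcal S$ be the family of those $S$ for which $e_S$ is the leading monomial of an element of $J'$. Then $|\mathcal S|=\dim J'$. Elements whose leading monomials have pairwise disjoint supports have nonzero product. By Lemma \ref{nilp}, $\mathcal S$ has no $s+1$ pairwise disjoint members. Now (\ref{matching}) gives $r_k\geq\binom{n-s}{j}=\binom{c-1}{k-1}$.
\end{proof}

\section{A Strong Syzygy Theorem}

We now return to the setting of \cite{GS}. As in that paper we use Shamash's theorem \cite{Sh}, \cite[Proposition 3.3.5]{Av}: if a non-zerodivisor $x\in\m-\m^2$ kills $M$ and $\bar R=R/(x)$, then $\beta_i^R(M)=\beta_i^{\bar R}(M)+\beta_{i-1}^{\bar R}(M)$ for all $i$. Taking alternating sums gives
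\begin{equation}\label{shamash}
r_j^R(M)=\beta_{j-1}^{\bar R}(M).
\end{equation}
Thus bounds on Betti numbers over the hypersurface become bounds on ranks over $R$.

\begin{thm}\label{strong}
Let $R$ be a regular local ring and let $x\in\m-\m^2$; for example, $x=p$ if $R$ is unramified of mixed characteristic $p$. Let $M$ have codimension $c$, and suppose that $x\Ext_R^{k+1}(M,\cdot)\equiv 0$ for some $0\leq k<c$. If $c\leq 6$, or if $M=R/I$ with $I$ generated by $c+1$ elements, then
$$\operatorname{rank}\Syz_j(M)\geq\binom{c-1}{j-1}\qquad\text{for all }j\geq 1.$$
\end{thm}

\begin{proof}
Dimension shifting along an injective resolution of $R$ shows that $x$ kills $\Ext^c_R(M,R)$. Localize at a prime of height $c$ in the support of $M$. Then $x$ kills $M^\vee\neq 0$, so $x$ is a non-unit and kills $M\simeq M^{\vee\vee}$. The ring $\bar R$ is still regular, of dimension $c-1$, so $x$ remains outside the square of the maximal ideal.

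By (\ref{shamash}) it suffices to know that $\beta_{j-1}^{\bar R}(M)\geq\binom{c-1}{j-1}$. This is classical for $c\leq 5$, and for $c=6$ it is Theorem \ref{main}. If $M=R/I$ with $I$ generated by $c+1$ elements, then $x$ is a minimal generator of $I$. Hence $I/(x)$ has grade $c-1$ and is generated by $c$ elements, and Theorem \ref{aci} applies.
\end{proof}

For example, if $R$ is regular and unramified, $pM=0$ and $c=6$, then the third and fourth syzygies of $M$ have rank at least $10$. The bound $2j-1$ of \cite{GS} would give $5$ and $7$.

\section{Final remarks on ranks of syzygies}

Our results fall short of the full Conjecture \ref{BEH}. In codimension five, part (2) predicts $r_3\geq 6$. For modules of finite length we have proved $r_3\geq 4$, and $r_3\geq 5$ when $r_2=5$. This suffices for part (1) but not for part (2). For $c\geq 6$, part (1) remains open in general. For almost complete intersections we have proved part (1) in full, but part (2) only for $k\leq c/2+1$ or under the hypotheses of Theorem \ref{strong}.

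The hypothesis on $R$ in Theorem \ref{main} is used only once, in fact (5) of the proof of Theorem \ref{rankfour}, to know that a Dutta multiplicity is non-negative. The theorem therefore holds over an arbitrary local ring whenever the resolution obtained in \S\ref{finlength} has non-negative Dutta multiplicity. Without that information, Theorem \ref{fivefive} and the Syzygy Theorem still show that a finite length counterexample to Conjecture \ref{BEH}(1) in dimension five would have $r_3=3$, and $r_2=6$ or $r_4=6$.

\end{document}
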